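# p-adic differential equations and the locally analytic Langlands correspondence in families

Claude

*Autonomous unpublished manuscript*

**Abstract.** By integrating the infinitesimal action of $\mathfrak{gl}_2$, we extend Colmez's locally analytic correspondence for $\mathrm{GL}_2(\mathbf Q_p)$ to all affinoid families of rank two $(\varphi,\Gamma)$-modules over the Robba ring.

## 1. Introduction

This article constructs the locally analytic $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbf Q_p)$ over an arbitrary affinoid base. To our knowledge, the only non-étale families treated before were the regular trianguline ones [GR]. We start from the differential operator with which Dospinescu [Do2] computes Jacquet modules.

### 1.1. Notation

Let $A$ be an affinoid $\mathbf Q_p$-algebra, possibly non-reduced. An *Artinian algebra* is a finite-dimensional local $\mathbf Q_p$-algebra. An element of $A$ which vanishes in every Artinian quotient is zero.

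For an interval $I$, let $\mathcal R_A^I$ be the ring of functions on $\operatorname{Sp}A\times\{v_p(T)\in I\}$. Put $\mathcal R_A=\bigcup_r\mathcal R_A^{]0,r]}$, and let $\mathcal R_A^+$ be the ring of functions on $\operatorname{Sp}A\times\mathbb D$, where $\mathbb D$ is the open unit disc. These rings carry the usual actions of $\varphi$ and of $\Gamma=\{\sigma_a: a\in\mathbf Z_p^*\}$. Put $t=\log(1+T)$ and $\chi(x)=x|x|$.

Let $G=\mathrm{GL}_2(\mathbf Q_p)$, $K=\mathrm{GL}_2(\mathbf Z_p)$, and
$$u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \pi=\begin{pmatrix}p&0\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Let $U=u(\mathbf Q_p)$, and let $a^+,u^+,u^-,a^-$ be the elementary matrices $E_{11},E_{12},E_{21},E_{22}$ in $\mathfrak g=\mathfrak{gl}_2$.

Throughout, $\Delta$ is a $(\varphi,\Gamma)$-module of rank two over $\mathcal R_A$, in the sense of [KPX]. We write $\Delta^I$ for its sections over $I$, $\psi$ for the left inverse of $\varphi$, and $\nabla$ for the infinitesimal action of $\Gamma$.

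Locally on $\operatorname{Sp}A$, one has $\wedge^2\Delta\simeq\mathcal R_A(\delta)$ for a character $\delta:\mathbf Q_p^*\to A^*$ [KPX, 6.2.14]. We assume that this holds globally; the general case follows by gluing. Let $\omega=\delta\chi^{-1}$, and let $\kappa$ be its derivative at $1$. The Sen polynomial of $\Delta$ has the form $P(X)=X^2-(\kappa+1)X+c$, and Cayley–Hamilton gives $P(\nabla)\Delta^I\subset t\Delta^I$.

### 1.2. The correspondence over a field

Suppose that $A$ is a field and that $\Delta$ is indecomposable. Colmez [Co2] shows that $\Delta$ extends uniquely to a $G$-equivariant sheaf on $\mathbf P^1=\mathbf P^1(\mathbf Q_p)$ with central character $\omega$ and of analytic type. This last condition means that the sections are LF-spaces on which the distribution algebras of compact open subgroups act continuously. He obtains an exact sequence
$$0\to\Pi(\Delta)^*\otimes\omega\to\Delta\boxtimes\mathbf P^1\to\Pi(\Delta)\to0.$$
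If $\Delta=D_{\rm rig}(V)$ with $V$ absolutely irreducible, then $\Pi(\Delta)$ is the space of locally analytic vectors of the irreducible unitary representation $\Pi(V)$. In that case the left-hand term is its own orthogonal [Co1, V.2.20].

Colmez uses Banach representations when $\Delta$ is isoclinic, and extensions of principal series otherwise. A general family has fibres of both kinds, and it has neither an étale model nor a triangulation. Gaisin and Rodrigues Jacinto [GR] extended the second construction to regular trianguline families. Étale families are covered, on the Banach side, by [Co1] and [DEG].

The general case matters for the analytic categorical conjecture of Emerton, Gee and Hellmann [EGH, §6.2]. Their functor should have a kernel $\mathcal L_\infty$ on the stack of $(\varphi,\Gamma)$-modules, expected to be the family version of $\Pi(\Delta)^*$. Wu [Wu, §1.5] records that no construction of it was available.

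### 1.3. The correspondence in families

**Theorem 1.1.** *There is a unique analytic $G$-equivariant sheaf on $\mathbf P^1$ (see §2.1), with central character $\omega$, whose sections over $\mathbf Z_p$ are $\Delta$ and on which $u^-=-t^{-1}P(\nabla)$. It commutes with base change. Its module of global sections $\mathbf V=\Delta\boxtimes\mathbf P^1$ has a nondegenerate $A$-bilinear pairing satisfying $\{gx,gy\}=\omega(\det g)\{x,y\}$.*

We fix in §2.3 a subgroup $C\simeq\mathbf Z_p$ of $K$, contained in a nonsplit torus. Its distribution algebra $\mathcal D(C,A)$ is identified with $\mathcal R_A^+$.

**Theorem 1.2.** *For every $A$ and $\Delta$ there is a canonical closed $G$-stable $A$-submodule $M=M(\Delta)$ of $\mathbf V$ with the following properties.*

1) *$M$ is finitely generated over $\mathcal D(C,A)$, hence over $\mathcal D(K,A)$. It is the module of sections of a coherent sheaf on $\operatorname{Sp}A\times\mathbb D$, whose germs along the boundary of $\mathbb D$ form $\mathbf V$. This sheaf commutes with flat base change.*

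2) *Call a point $\mathfrak m$ special if $M(\Delta_{\mathfrak m})\neq M(\Delta_{\mathfrak m})^\perp$. The special points form a Zariski closed set. One has $M^\perp\subset M$, and $M/M^\perp$ is a finite $A$-module supported on this set. If this set contains no associated prime of $A$, then $M=M^\perp$.*

3) *If no point is special, then $M$ is projective over $\mathcal D(C,A)$ and commutes with arbitrary base change. The quotient $\Pi(\Delta)=\mathbf V/M$ is a locally analytic representation, and there is an exact sequence*
$$0\to\operatorname{Hom}_{A,\rm cont}(\Pi(\Delta),A)\otimes\omega\to\Delta\boxtimes\mathbf P^1\to\Pi(\Delta)\to0.$$

4) *At a special point the Sen weights differ by a nonzero integer. After a finite extension, the fibre is an extension of $\mathcal R(\delta_2)$ by $\mathcal R(\delta_1)$ with $\delta_1(p)/\delta_2(p)\in p^{\mathbf Z}$.*

5) *A fibre $D_{\rm rig}(V)$ with $V$ absolutely irreducible is never special, and its representation is $\Pi(V)^{\rm an}$.*

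Compatibility with flat base change makes $M$ a sheaf on the smooth charts of the stack of rank two $(\varphi,\Gamma)$-modules. This is the family version of Colmez's construction asked for above. We do not prove the categorical properties conjectured in [EGH].

### 1.4. Jacquet modules and faithfulness

The first assertion below extends the computation of [Do2] to families.

**Theorem 1.3.** *Let $\Delta$ and $\Delta'$ be arbitrary families over $A$.*

1) *One has $M(\Delta)^U=w\cdot\{z\in\Delta: P(\nabla)z=0\}$.*

2) *Every topological $A[G]$-isomorphism $M(\Delta)\simeq M(\Delta')$ comes from a unique isomorphism $\Delta\simeq\Delta'$.*

### 1.5. The method and its sources

The formula for $u^-$ is due to Dospinescu [Do1]. In [Do2] he uses it to turn $U$-invariance into a differential equation with finitely many independent solutions, and passes from the Lie algebra to the group by conjugating with $\pi$.

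We take the formula as a definition, as Wu does for the $\mathfrak g$-action in families. Conjugation by $\pi$ then integrates it (§2). The same formula gives a difference equation for the determinant of Iwasawa cohomology, which forces the functional equation of $w$, even in nilpotent directions (§3). The module $M$ is the orthogonal of the generic eigenvectors of $\pi$ (§4). No density of crystalline or trianguline points is used.

The use of these eigenvectors goes back to [Co1] and [CDP]. The relation between $w$ and the determinant of Iwasawa cohomology is due to Nakamura [Na]. Lemma 3.3 is in the spirit of Perrin-Riou's $\delta(V)$ theorem, and Lemma 4.1 resembles Kedlaya's approximation arguments. For $\Gamma$, Proposition 2.1 is known [KPX, 3.1.1]. Restriction to tori also appears in the mod $p$ theory [DLLM].

## 2. The sheaf $\Delta\boxtimes\mathbf P^1$

Fix a small rational $r_0>0$, not of the form $p^j/(p-1)$ with $j\in\mathbf Z$. All compact intervals will have their endpoints in $r_0p^{-\mathbf N}$. In particular, $t$ is invertible on every circle $[s,s]$ that we use.

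### 2.1. Integrating the infinitesimal action

Let $\left(\begin{smallmatrix}p^ka&b\\0&1\end{smallmatrix}\right)$ act on $\Delta$ by $(1+T)^b\varphi^k\sigma_a$, for $k\ge0$, $a\in\mathbf Z_p^*$ and $b\in\mathbf Z_p$. Let the centre act by $\omega$. The upper triangular subgroup $B_0$ of $K$ then acts on each Banach space $\Delta^I$, locally analytically for the operator norm [KPX, 2.2.14]. Define bounded operators on $\Delta^I$ by
$$u^+=t,\qquad a^+=\nabla,\qquad a^-=\kappa-\nabla,\qquad u^-=-t^{-1}P(\nabla).\tag{1}$$
Since $\nabla t=t(\nabla+1)$, we have
$$u^+u^-=-P(\nabla),\qquad u^-u^+=-P(\nabla+1).\tag{2}$$
Hence (1) is an action of $\mathfrak g$. It is compatible with conjugation by $\varphi$ and by $\Gamma$. It is also compatible with $u(b)$, because $u(b)\nabla u(-b)=\nabla-bt$ gives
$$u(b)u^-u(-b)=u^-+b(a^+-a^-)-b^2u^+.$$

For $n\geq1$, let $J_n\subset K$ be the group of matrices that are upper triangular modulo $p^n$. We call an equivariant sheaf extending the above action on $\Delta$ *analytic* if, for $I$ close to $0$, the action of $J_1$ extends to $\Delta^I$ and is locally analytic for the operator norm.

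*Construction of the sheaf.* Let $I_0=[r_0/p,r_0]$. For large $m$, the exponential of (1) defines an action of $1+p^mM_2(\mathbf Z_p)$ on $\Delta^{I_0}$ and on its two boundary circles. Together with the action of $B_0$, it gives an action $\rho_0$ of $J_m$.

The group $\pi J_{n+1}\pi^{-1}$ has index $p$ in $J_n$, with coset representatives $u(i)$, and
$$\Delta^{I/p}=\bigoplus_{i=0}^{p-1}(1+T)^i\varphi(\Delta^I).$$
So an action of $J_{n+1}$ on $\Delta^I$ induces an action of $J_n$ on $\Delta^{I/p}$. If the former extends $B_0$ and has derivative (1), so does the latter. Iterating, we get an action $\rho_k$ of $J_{\max(1,m-k)}$ on $\Delta^{I_0/p^k}$.

On the circle $r_0/p$, the actions $\rho_0$ and $\rho_1$ have the same derivative. They therefore agree on some $J_{m'}$ with $m'\geq m$. Inducing $k$ times shows that $\rho_k$ and $\rho_{k+1}$ agree on $J_1$ on their common circle when $k\geq m'$. They glue to an action of $J_1$ on $\Delta$ satisfying
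$$g\varphi(z)=\varphi(\pi^{-1}g\pi\cdot z)\qquad(g\in\pi J_2\pi^{-1}).\tag{3}$$
Any analytic action with derivative (1) satisfies (3), and agrees with the exponential near $1$ on a fixed interval. This proves uniqueness, and hence compatibility with base change.

Let $Z_G$ be the centre and $\varpi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$. The group $G$ is the amalgam of $KZ_G$ and $\langle J_1Z_G,\varpi\rangle$ along $J_1Z_G$. The second group acts on the induced module $\mathbf V=\Delta\oplus\varpi\Delta$. Since $w\varpi=\pi$, we have
$$\operatorname{Ind}_{J_1Z_G}^{KZ_G}(\varpi\Delta)=\varpi\Delta\oplus\bigoplus_i u(i)\pi\Delta.$$
By (3), the map $u(i)\pi z\mapsto(1+T)^i\varphi(z)$ identifies this $J_1Z_G$-module with $\mathbf V$. Thus $G$ acts on $\mathbf V$.

Let $\operatorname{Res}_{\mathbf Z_p}$ be the projection onto $\Delta$, and put $\operatorname{Res}_{g\mathbf Z_p}=g\operatorname{Res}_{\mathbf Z_p}g^{-1}$. The two decompositions above show that these projectors are additive, so they define the sheaf. ∎

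The group $K$ acts locally analytically on $\mathbf V^I=\Delta^I\oplus\varpi\Delta^{pI}$, and $\mathbf V=\bigcup_r\mathbf V^{]0,r]}$. We write $z^*=\operatorname{Res}_{\mathbf Z_p^*}z$.

### 2.2. The pairing

For $x,y\in\Delta$, put
$$\{x,y\}=\operatorname{res}\Big(\sigma_{-1}(x)\wedge y\,\frac{dT}{1+T}\Big).$$
This pairing is nondegenerate and can be computed on any circle. The summands $(1+T)^i\varphi(\Delta)$ are mutually orthogonal, and $\{gx,gy\}=\omega(\det g)\{x,y\}$ for $g\in B_0$ and for $g=\pi$.

The adjoints of $t$ and $\nabla$ are $-t$ and $\kappa-\nabla$. As $P(\kappa-X)=P(X+1)$, the adjoint of $u^-$ is $-u^-$. The invariance passes to exponentials and to induced actions, so it holds for $J_1$.

Declare $\Delta$ and $\varpi\Delta$ orthogonal, and set $\{\varpi x,\varpi y\}=\omega(-p)\{x,y\}$. The resulting pairing is invariant, up to $\omega\circ\det$, under both groups of the amalgam. This completes the proof of Theorem 1.1. Note also that $\{y,x\}=-\omega(-1)\{x,y\}$.

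### 2.3. Restriction to tori

We consider two pairs $(Y,\Omega)$, where $Y\in\mathfrak g$ and $\Omega\subset\mathbf P^1$:

- $Y=a^+$ and $\Omega=\mathbf Z_p^*$;
- $Y=Y_0-\frac12\operatorname{tr}Y_0$ and $\Omega=\mathbf P^1$, where $Y_0\in M_2(\mathbf Z_p)$ has irreducible characteristic polynomial modulo $p$.

In both cases the vector field of $Y$ is a unit on $\Omega$. Put $Z=\exp(p^3Y)-1$. In the second case, let $C=\exp(p^3\mathbf Z_pY)$.

**Proposition 2.1.** *For $I$ close to $0$, the action of $Z$ makes $\operatorname{Res}_\Omega\mathbf V^I$ a finite projective module over the functions on $\operatorname{Sp}A\times\{v_p(Z)\in p^3I\}$.*

*Proof.* By gluing, it suffices to treat $I/p^n$ for large $n$, where $I$ is a fixed interval $[s/p,s]$ or one of its boundary circles.

The module $\operatorname{Res}_\Omega\mathbf V^{I/p^n}$ is the direct sum of the spaces $k\pi^n\Delta^I$, indexed by the discs $k\cdot p^n\mathbf Z_p\subset\Omega$ with $k\in K$. The stabiliser of such a disc in $\exp(p^3\mathbf Z_pY)$ is generated by $\exp(p^nY)$. This element acts on $\Delta^I$ through $g=\pi^{-n}k^{-1}\exp(p^nY)k\pi^n$. After multiplying $k$ by a diagonal matrix, $g$ tends to $u(1)$ as $n\to\infty$, uniformly in the disc. So $T'=g-1$ tends to $T$ in operator norm.

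Write $\Delta^I$ as a direct summand of a free $\mathcal R_A^I$-module with basis $(e_j)$, and let $T'$ act as $T$ on the complement. Given $\varepsilon<1$, for large $n$ the operator $T'$ is invertible and $\|T'^{\pm1}-T^{\pm1}\|\le\varepsilon\|T^{\pm1}\|$. Hence $\|T'^i-T^i\|\leq\varepsilon|T^i|$ for all $i\in\mathbf Z$. The map $\sum f_j(T)e_j\mapsto\sum f_j(T')e_j$ is then within $\varepsilon$ of the identity, so it is bijective.

Thus $\Delta^I$ is projective of rank two for the action of $\mathcal R_A^I$ through $T'$. Inducing from the stabilisers gives the result. ∎

Fix $r$ so that this holds on $]0,p^2r]$, and put $s_n=r/p^n$. For $C$ we obtain a vector bundle $\mathcal V$ on an annulus at the boundary of $\operatorname{Sp}A\times\mathbb D$, with sections $\mathbf V^I$.

Let $W$ be the character variety of $\Gamma$, a finite union of open discs. In the first case, put
$$W^I=\{v_p(Z)\in p^3I\},\qquad \rho_n=p^{-p^3s_n},\qquad W_n=\{|Z|\le\rho_n\}.$$
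The proof above shows that the modules $\mathcal G^I=(\Delta^I)^{\psi=0}$ form a vector bundle $\mathcal G$ of rank two on $\operatorname{Sp}A\times W^{]0,r]}$. We take $r$ small enough that the $W^I$ are unions of annuli and that the character $a\mapsto a$ lies in $W_0$.

**Lemma 2.2.** *There is $n_0$ such that, for $n\ge n_0$ and $I\subset[s_n,pr]$, the element $Z$ attached to $\Gamma$ has spectral radius at most $\rho_n$ on $\Delta^I$.*

*Proof.* It suffices to treat circles. On $\Delta^{[r,r]}$ and $\Delta^{[pr,pr]}$ the spectral radius is less than $1$, by continuity of the action. Now use induction and the decomposition $\Delta^{[s_j,s_j]}=\mathcal G^{[s_j,s_j]}\oplus\varphi\Delta^{[s_{j-1},s_{j-1}]}$. ∎

For a function $f$ near the boundary of $W$ or of $\mathbb D$, let $\operatorname{res}f$ be the sum of the residues of $f$ times a fixed invariant differential. Call $f$ *holomorphic* if it extends to the whole of $W$ or $\mathbb D$. This is equivalent to $\operatorname{res}(\lambda f)=0$ for every group element $\lambda$.

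Define function-valued forms on $\mathcal G$ and on $\mathcal V$ by
$$\operatorname{res}(\lambda\langle x,y\rangle_\Gamma)=\{\lambda x,wy\},\qquad \operatorname{res}(\lambda\langle x,y\rangle_C)=\{\lambda x,y\},$$
for all functions $\lambda$. The right-hand sides are continuous in $\lambda$ on each circle, so these formulas define convergent Laurent series.

By §2.2, $\{x,wy\}=-\{y,wx\}$ and $\{\sigma_ax,wy\}=\{x,w\sigma_ay\}$. Hence $\langle\ ,\ \rangle_\Gamma$ is bilinear and alternating. The form $\langle\ ,\ \rangle_C$ is sesquilinear for the inversion of $C$; all duals on $\mathbb D$ will be twisted by this involution.

## 3. The involution $w$ and Iwasawa cohomology

### 3.1. Behaviour at the boundary

For $\alpha\in A^*$, consider the complex
$$\mathcal C_\alpha=[\Delta\xrightarrow{\psi-\alpha}\Delta]$$
in degrees $0$ and $1$. By [KPX, §4.4], it is a perfect complex over the functions on $\operatorname{Sp}A\times W$, and it commutes with derived base change in $A$. We may replace $\Delta$ by $\Delta^{]0,r]}$, since $\psi$ is locally nilpotent on the quotient. We need the following uniformity in $\alpha$.

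**Proposition 3.1.** *For every affinoid $A$-algebra and every unit $\alpha$ in it, the map $z\mapsto z^*$ identifies $\mathcal C_\alpha$ with $\mathcal G$ outside $W_{n_0}$.*

*Proof.* We check this on derived fibres. So let the base be a field, and let $z_0$ be a scalar with $\rho_{n-1}<|z_0|\le\rho_n$, where $n>n_0$. Let $\overline{\mathcal G}$ be the fibre of $\mathcal G$ at $Z=z_0$.

By Lemma 2.2, $Z-z_0$ is invertible on $\Delta^I$ for $I\subset[s_{n-1},pr]$. By Mayer–Vietoris, it therefore has the same kernel and cokernel on $\Delta^{[s_j,pr]}$ as on $\Delta^{[s_j,r]}$. Now
$$\Delta^{[s_j,r]}=\mathcal G^{[s_j,r]}\oplus\varphi\Delta^{[s_{j-1},pr]}.$$
By induction on $j\ge n$, the operator $Z-z_0$ is injective on $\Delta^{[s_j,r]}$, with cokernel $\bigoplus_{i=0}^{j-n}\varphi^i\overline{\mathcal G}$.

By Mittag-Leffler, it is injective on $\Delta^{]0,r]}$, with cokernel $\prod_{i\geq0}\varphi^i\overline{\mathcal G}$. On this product $\psi$ is the shift. So $\psi-\alpha$ is surjective, and its kernel projects isomorphically onto the first factor. ∎

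### 3.2. A difference equation

Let $X$ be the coordinate on $\mathbf G_m$. The complexes $\mathcal C_X$ over closed annuli glue to a perfect complex on $\operatorname{Sp}A\times\mathbf G_m\times W$.

**Proposition 3.2.** *Suppose that $A$ is Artinian. The map $\langle\ ,\ \rangle_\Gamma:\wedge^2\mathcal G\to\mathcal O$ extends to an isomorphism $\det\mathcal C_X\simeq\mathcal O$ over $\mathbf G_m\times W$.*

*Proof.* Let $\theta$ be the translation of $W$ given by $\theta(\sigma_a)=a\sigma_a$, so that $\theta(\nabla)=\nabla+1$. We have $\lambda t=t\theta(\lambda)$ and $\psi t=p^{-1}t\psi$. Multiplication by $t$ is therefore a $\theta^{-1}$-semilinear map $\mathcal C_X\to\mathcal C_{X/p}$.

**Lemma 3.3.** *The induced map on determinants is $P(\nabla)$ times an isomorphism.*

*Proof.* We have $\Delta^{]0,r]}/t=\prod_nD_n$, where $D_n$ is the part supported at the primitive $p^n$-th roots of unity. The map $\psi:D_{n+1}\to D_n$ is surjective. The cone of $t$ is thus the pullback to $\mathbf G_m\times W$ of $\varprojlim D_n$, placed in degree $0$.

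After a finite extension of scalars, $D_n$ is induced from the representation of $1+p^n\mathbf Z_p$ on one fibre of $\Delta$. Frobenius identifies these fibres for different $n$. So, for large $n$, the element $\gamma_n=\sigma_{\exp(p^n)}$ acts on the fibre by $\exp(p^n\Theta)$, where $\Theta$ has characteristic polynomial $P$. Hence $D_n$ is the cokernel of $\gamma_n-\exp(p^n\Theta)$ on $\mathcal O_W^2$.

On a fixed $W_m$ and for large $n$, this matrix is $\nabla-\Theta$ times an invertible matrix. In particular the length of $D_n$ over $W_m$ stabilises, and the transition maps become isomorphisms there. The cone therefore has a two-term free resolution with determinant $P(\nabla)$. The lemma follows from the formalism of determinants [KM]. ∎

On the other hand, $wu^+w=u^-$ and (2) give
$$\{tx,wty\}=\{u^+x,u^-wy\}=\{P(\nabla+1)x,wy\}.$$
Residues are invariant under translation, so
$$\langle tx,ty\rangle_\Gamma=P(\nabla)\,\theta^{-1}\langle x,y\rangle_\Gamma.\tag{4}$$
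Thus $\det(t)/P(\nabla)$ is a semilinear isomorphism $\det\mathcal C_X\simeq\det\mathcal C_{X/p}$ which respects $\langle\ ,\ \rangle_\Gamma$ outside $W_{n_0}$.

First work over the residue field of $A$. The form is nonzero on each boundary annulus, by nondegeneracy, and its zero set is stable under $\theta$. The orbits of $\theta$ are infinite and accumulate on themselves, so this zero set is empty. Hence $\langle\ ,\ \rangle_\Gamma$ is perfect outside $W_{n_0}$.

For the remaining step we may extend scalars to $\mathbf C_p$. Fix $m>n_0$ and a closed annulus $S\subset\mathbf G_m$. Line bundles on a product of a closed annulus and a closed disc are trivial [vdP], and the same then holds on nilpotent thickenings. Choose a generator of $\det\mathcal C_X$ on $S\times W_m$. Its image under $\langle\ ,\ \rangle_\Gamma$ is a unit $f$ on $S\times W^{[s_m,s_m]}$.

For $a\in\mathbf Z_p^*$, let $\Phi(X,a)$ be the sum of the residues of $\sigma_a\,df/f$, the differential being taken along $W$. It does not depend on the generator, so it is an analytic function of $X\in\mathbf G_m$. By Lemma 3.3 and (4),
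$$\Phi(X/p,a)=a\,\Phi(X,a).$$
Writing $\Phi=\sum_j\Phi_j(a)X^j$, we get $(p^{-j}-a)\Phi_j(a)=0$. So $\Phi(X,a)=0$ for $a\neq1$, and for $a=1$ by continuity.

Therefore $df/f$ extends to $S\times W_m$. We claim that $f$ extends to a unit there. This can be checked on the Artinian quotients of $A\widehat\otimes\mathcal O(S)$.

Over a field, a unit on the boundary circle of a disc with coordinate $z$ has the form $cz^kf_+f_-$. Here $f_+$ and $f_-$ are principal units, power series in $z$ and $z^{-1}$ respectively with constant term $1$. The absence of a polar part in $df/f$ forces $k=0$ and $f_-=1$.

Over an Artinian algebra, $f$ is such a unit times $\exp(h)$, with $h$ nilpotent. Then $dh$ has no polar part, so neither does $h$. ∎

### 3.3. Eigenvectors of $\pi$

For $\alpha\in A^*$, put
$$\alpha'=(\alpha\omega(p))^{-1},\qquad E_\alpha=\ker(1-\alpha\pi)\subset\mathbf V,\qquad N_\alpha=\Delta^{\psi=\alpha}.$$
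Then $wE_\alpha=E_{\alpha'}$. The map $v\mapsto(\operatorname{Res}_{\mathbf Z_p}v,\operatorname{Res}_{\mathbf Z_p}wv)$ identifies $E_\alpha$ with
$$\{(z,z')\in N_\alpha\times N_{\alpha'}: z'^*=wz^*\}.\tag{5}$$
Indeed, the conditions on $z$ and $z'$ say that $(\pi^{-1}-\alpha)v$ vanishes on $\mathbf Z_p$ and on its complement, respectively. In particular $E_\alpha\subset\mathbf V^{]0,r]}$.

For $z\in N_\alpha$ and $z'\in N_{\alpha'}$, we have $\{z,z'\}=\{z^*,z'^*\}+\{\alpha\varphi z,\alpha'\varphi z'\}$. The last term equals $\{z,z'\}$, so
$$\{z^*,z'^*\}=0.\tag{6}$$

Over a field, the space $\mathrm{Sol}=\Delta^{P(\nabla)=0}$ is finite-dimensional [Do2, Prop. 2.1], and $\varphi$ is bijective on it. We say that $\alpha$ is *regular* at a point of $\operatorname{Sp}A$ if, in the fibre, neither $\alpha^{-1}$ nor $\alpha'^{-1}$ lies in $p^{\mathbf Z}\cdot\operatorname{Spec}(\varphi|\mathrm{Sol})$. At a given point, the irregular values form finitely many cosets of $p^{\mathbf Z}$.

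Above a regular point, $\mathcal C_\alpha$ is a vector bundle. Indeed, its derived fibres are Herr complexes of twists of $\Delta$. By Tate duality [Li], a nonzero $H^0$ or $H^2$ gives an eigenvector of $\varphi$ and $\Gamma$ in $\Delta$, with $\varphi$-eigenvalue $\alpha^{-1}$ or $\alpha'^{-1}$. Write this eigenvector as $t^je$ with $e\notin t\Delta$. Since $P(\nabla)e$ is a scalar multiple of $e$ lying in $t\Delta$, we have $e\in\mathrm{Sol}$, contrary to regularity.

We use below the following standard fact. A coherent sheaf on $\operatorname{Sp}A\times\mathbb D$ supported in a closed subdisc is finite over $A$. In particular, its support has Zariski closed image in $\operatorname{Sp}A$.

**Proposition 3.4.** a) *If $\alpha$ is regular everywhere, then $\psi-\alpha$ is surjective on $\Delta^{]0,r]}$ and $\operatorname{Res}_{\mathbf Z_p}:E_\alpha\to N_\alpha$ is bijective. Moreover, every element of $\Delta^{\psi=0}$ orthogonal to $E_{\alpha'}$ lies in $(1-\alpha\varphi)N_\alpha$.*

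b) *Let $A'$ be an Artinian $A$-algebra on which $\alpha$ is regular. Then the image of $E_\alpha$ generates $E_\alpha(\Delta_{A'})$ over $A'$.*

*Proof.* a) The complex $\mathcal C_\alpha$ is a vector bundle with sections $N_\alpha$. So $\psi-\alpha$ is surjective, and $z\mapsto z^*$ is injective on $N_\alpha$.

Apply Proposition 3.2 to the Artinian quotients of $A$. It shows that $\langle\ ,\ \rangle_\Gamma$ extends to a perfect form on $\mathcal C_\alpha$. Consequently, an element $x\in\Delta^{\psi=0}$ is of the form $z^*$, with $z\in N_\alpha$, exactly when $\langle x,z_1^*\rangle_\Gamma$ is holomorphic for all $z_1\in N_\alpha$. This means that $x$ is orthogonal to all the $wz_1^*$.

By (6), and by symmetry in $\alpha$ and $\alpha'$, the involution $w$ exchanges the images of $N_\alpha$ and $N_{\alpha'}$ in $\Delta^{\psi=0}$. Both remaining assertions follow, using (5).

b) Let $\Sigma\subset\operatorname{Sp}A$ be the set above which $\mathcal C_\alpha$ or $\mathcal C_{\alpha'}$ fails to be a vector bundle. It is Zariski closed by Proposition 3.1. Choose $f\in A$ vanishing on $\Sigma$ and mapping to $1$ in $A'$. Let $\mathcal N$ be the coherent sheaf $\mathcal H^0(\mathcal C_{\alpha'})$.

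The polar coefficients of $\langle\ ,\ \rangle_\Gamma$ on $N_{\alpha'}$ vanish wherever $f\neq0$, by a). So they are killed by a fixed power $f^i$. The form $f^i\langle\ ,\ \rangle_\Gamma$ defines a map $\mathcal N\to\mathcal N^\vee$ which is an isomorphism where $f\neq0$. Its cokernel is killed by a power $f^j$: on $W_{n_0+1}$ by noetherianity, and outside $W_{n_0}$ because the form is perfect there.

For $z\in N_\alpha$, formula (6) shows that $wz^*$ defines a section of $\mathcal N^\vee$. By Theorem B, $f^jwz^*=z'^*$ for some $z'\in N_{\alpha'}$. So $f^jz$ extends to an element of $E_\alpha$.

Finally, $\mathcal C_\alpha$ is a vector bundle where $f\ne0$. By Theorem B again, the image of $N_\alpha$ generates $N_\alpha(\Delta_{A'})$, which equals $E_\alpha(\Delta_{A'})$ by a). ∎

## 4. The module $M(\Delta)$

### 4.1. Elements of finite order

In §§4.1 and 4.2, the algebra $A$ is Artinian. Choose a basis of $\Delta^{]0,r]}$, with Gauss norms $|\cdot|_s$. On the circle $s_n$, put
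$$\|y\|_n=\max_{i\in\mathbf Z_p}|\psi^n((1+T)^{-i}y)|_r.$$
We say that $y$ has *finite order* if $\|y\|_n=O(\Lambda^n)$ for some $\Lambda$.

**Lemma 4.1.** *Elements of finite order are dense in $\Delta^{]0,r]}$, and in $N_\alpha$ for regular $\alpha$.*

*Proof.* We treat $N_\alpha$. The other case is identical, with $\Delta$ in place of $\mathcal C_\alpha$ and $\mathcal G$.

Cut the Laurent expansion of $c\in\Delta^{[s_1,s_1]}$ at degree $d$. This gives $c=c^++c^-$, with $c^+\in\Delta^{[s_1,s_0]}$ and $c^-\in\Delta^{[s_2,s_1]}$. For a constant $c_0$ independent of $d$,
$$\|c^\pm\|_1\le c_0\|c\|_1,\qquad \|c^+\|_0\le c_0p^{-d(s_0-s_1)}\|c\|_1,\qquad\|c^-\|_2\le c_0p^{d(s_1-s_2)}\|c\|_1.$$
Fix $\mu$ with $s_1-s_2<\mu<s_0-s_1$, and put $\Lambda=p^{d\mu}$.

For $n\geq2$ and $c\in\mathcal G^{[s_n,s_n]}$, apply this splitting to the components of $c=\sum_i(1+T)^i\varphi^{n-1}(c_i)$. For large $d$ we obtain $c=c^++c^-$ in $\mathcal G$, with
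$$\|c^\pm\|_n\le c_0\|c\|_n,\qquad\|c^+\|_{n-1}\le\tfrac12\Lambda^{-1}\|c\|_n,\qquad\|c^-\|_{n+1}\le\tfrac12\Lambda\|c\|_n.$$

Fix $m>n_0$, and cover $W$ by $W_m$ and the annuli $W^{[s_{n+1},s_n]}$ with $n\geq m$. Norm the Čech cochains of $\mathcal C_\alpha$ by giving the circle $s_n$ the weight $\Lambda^{m-n}$, and by using a fixed norm on $\mathcal C_\alpha(W_m)$. On the circle $s_m$, Tate acyclicity provides a splitting with a bound independent of $d$.

For large $d$, these splittings attach to each bounded $1$-cochain $c$ a $0$-cochain of norm at most $c_1\|c\|$, whose coboundary is within $\frac12\|c\|$ of $c$. Here $c_1$ is independent of $d$. By iteration, $c$ is the coboundary of a cochain of norm at most $c_1\|c\|$.

Given $z\in N_\alpha$, take the cochain equal to $z$ on $W_m$ and on the first annulus, and equal to zero elsewhere. Its coboundary has norm $\Lambda^{-1}\|z^*\|_{m+1}$. Correcting it gives $z_1\in N_\alpha$ with $\|z_1^*\|_n=O(\Lambda^n)$, and $z_1$ tends to $z$ on $W_m$ as $d\to\infty$. The equation $z_1=z_1^*+\alpha\varphi(z_1)$ shows that $z_1$ has finite order. ∎

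### 4.2. Artinian coefficients

Define $M=M(\Delta)$ to be the orthogonal of all the $E_\alpha$ with $\alpha\in\mathbf Q_p^*$ regular. For an affinoid $S\subset\mathbf G_m$, write $E_X(S)$ for the module $E_X$ over $A\widehat\otimes\mathcal O(S)$. Let $S_j=\{|p|^j\le|X|\le|p|^{-j}\}$.

**Lemma 4.2.** *Suppose that $y\in\mathbf V$ is orthogonal to $E_\alpha$ for infinitely many $\alpha\in\mathbf Q_p^*$ of the same absolute value. Then $y$ is orthogonal to $E_\beta(\Delta_{A'})$ for every affinoid $A$-algebra $A'$ and every everywhere regular $\beta\in A'^*$. In particular $y\in M$. Moreover, $M$ is orthogonal to every $E_X(S_j)$.*

*Proof.* For large $j$ and $\mathbf v\in E_X(S_j)$, the function $\{y,\mathbf v\}$ has infinitely many zeros on $S_j$, so it vanishes. For $y\in M$ this holds for every $j$. To conclude, reduce to Artinian $A'$ and apply Proposition 3.4 b) to the map $X\mapsto\beta$. ∎

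It follows that $M$ is stable under $w$ and under the diagonal torus. It also contains every finite-dimensional $\pi$-stable subspace, since such a subspace is orthogonal to all but finitely many $E_\alpha$. In particular $E_\alpha\subset M$, and so $M^\perp\subset M$.

**Proposition 4.3.** *The module $M$ is stable under $G$.*

*Proof.* It suffices to prove that $y=u(1)v$ is orthogonal to $M$ whenever $v\in E_\alpha$ and $\alpha\in\mathbf Q_p^*$ is regular. Indeed, $u(-1)$, $w$ and the diagonal torus generate $G$.

By Lemma 4.1 and the open mapping theorem, we may assume that $z=\operatorname{Res}_{\mathbf Z_p}v$ has finite order. Using that lemma again, choose $e_1,e_2\in\Delta^{]0,r]}$ of finite order such that $e_1\wedge e_2$ is not a zero divisor. Let $\Lambda$ bound the growth of $z$, $e_1$ and $e_2$.

Choose a large $R\in p^{\mathbf Q}$, with $R>\Lambda$ and $R\notin|\alpha|p^{\mathbf Z}$, such that the circle $S=\{|X|=R\}$ consists of regular values. Then choose $\ell$ with $R|p^\ell/\alpha|<1$, and put
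$$Q(X)=\prod_{j=0}^{\ell-1}(1-\alpha p^{-j}X),\qquad y'=Q(\pi)y,\qquad y_n=\operatorname{Res}_{\mathbf Z_p}(\pi^ny').$$

For $n\geq0$ we have $\pi^ny=\alpha^{-n}u(p^n)v\in\mathbf V^{]0,r]}$. In each $\mathbf V^I$, for large $n$, this equals
$$\sum_{j\ge0}(p^j/\alpha)^n\,\frac{(u^+)^jv}{j!}.$$
The operator $Q(\pi)$ removes the terms with $j<\ell$. Hence $\pi^ny'=o(R^{-n})$ as $n\to+\infty$.

In the other direction, $y_{-n}=\psi^n(y_0)$, and $y_0$ is a linear combination of elements $(1+T)^{p^i}z$. So $y_{-n}=O(\Lambda^n)$ on each compact interval.

The series $\sum_{n\in\mathbf Z} y_nX^n$ therefore converges on $S$, and it is killed by $\psi-X$. By Proposition 3.4 a), it extends to an element $\mathbf v\in E_X(S)$. We can write $\mathbf v=\sum_n\pi^nv_0X^n$, and $v_0$ has the same restriction to $\mathbf Q_p$ as $y'$.

We claim that $v_0=y'$. The element $h=w(y'-v_0)$ is supported at $0$, and $\pi^n(y'-v_0)=o(R^{-n})$. Since $\pi^{-n}w=\omega(p)^{-n}w\pi^n$, we get
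$$\|h\|_n=|\psi^nh|_r=O((c/R)^n),$$
with $c$ independent of $R$. Decomposing into $\varphi^n$-components gives $|h\wedge e_i|_{s_n}\leq c'^n\|h\|_n\|e_i\|_n$ for $n\ge1$, with $c'$ also independent of $R$. For $R>cc'\Lambda$ the right-hand side tends to zero. The Gauss norms of a nonzero element of $\mathcal R_A$ are bounded below near the boundary. So $h\wedge e_1=h\wedge e_2=0$, and $h=0$.

Finally, $Q(X^{-1})$ is a unit on $S$. Let $y''$ be the constant coefficient of $\mathbf v/Q(X^{-1})$. It is orthogonal to $M$ by Lemma 4.2, and $Q(\pi)y''=v_0=Q(\pi)y$. Thus $y-y''$ lies in $\bigoplus_{j<\ell}E_{\alpha p^{-j}}$, which is also orthogonal to $M$. ∎

**Proposition 4.4.** *One has $M\subset\mathbf V^{]0,r]}$. For every regular $\alpha\in A^*$, the operator $1-\alpha\pi$ is surjective on $M$.*

*Proof.* Let $y\in M$, and put $x_n=\operatorname{Res}_{\mathbf Z_p^*}(\pi^ny)$. For large $k$,
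$$y=\pi^kf+\sum_{|n|<k}\pi^{-n}x_n+w\pi^kf',\qquad f,f'\in\Delta^{]0,r]}.$$
Write $f=(\psi-\alpha)g$ with $g\in\Delta^{]0,r]}$. Modulo $(1-\alpha\pi)\mathbf V$ we have $\psi g\equiv\alpha(g-g^*)$, and so $f\equiv-\alpha g^*$. Treating $f'$ in the same way, with $\alpha'$, gives
$$y\equiv x:=\sum_{|n|<k}\alpha^nx_n+x',\qquad x'\in\mathcal G^{]0,r]}.$$

Both $y$ and $(1-\alpha\pi)\mathbf V$ are orthogonal to $E_{\alpha'}$. By Proposition 3.4 a), $x\in(1-\alpha\varphi)N_\alpha$. We draw two conclusions.

First, $\sum\alpha^nx_n\in\mathcal G^{]0,r]}$ for all regular $\alpha\in\mathbf Q_p^*$. By Vandermonde, $x_0\in\mathcal G^{]0,r]}$. The same holds for every $K$-translate of $y$, by Proposition 4.3, and the $K$-translates of $\mathbf Z_p^*$ cover $\mathbf P^1$. Hence $y\in\mathbf V^{]0,r]}$.

Second, $y=(1-\alpha\pi)y_1$ for some $y_1\in\mathbf V$. The vector $y_1$ is orthogonal to $E_\beta$ whenever $\beta$ is regular and $1-\alpha\beta\omega(p)$ is a unit. By Lemma 4.2, $y_1\in M$. ∎

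### 4.3. Arbitrary families

Let $A$ be any affinoid algebra. Let $M_1\subset\mathbf V^{]0,r]}$ be the $A[K]$-module generated by the Laurent coefficients of the elements of all the $E_X(S_j)$. Put
$$M(\Delta)=M_1^\perp.$$

For an Artinian $A$-algebra $A'$, the orthogonal of the image of $M_1$ in $\mathbf V_{A'}$ is the module $M(\Delta_{A'})$ of §4.2. One inclusion follows from Lemma 4.2 and Proposition 4.3. The other follows from Proposition 3.4 b), applied to the maps $X\mapsto\alpha$.

So $M(\Delta)$ consists of the vectors whose image in every Artinian quotient $A'$ lies in $M(\Delta_{A'})$. This has three consequences:

- $M(\Delta)$ is stable under $G$.
- $M_1\subset M(\Delta)$, because $M(\Delta_{A'})^\perp\subset M(\Delta_{A'})$.
- For every affinoid $A$-algebra $A'$, the module $M(\Delta_{A'})$ is the orthogonal of the image of $M_1$.

Since $M_1$ is $C$-stable, a vector $y$ lies in $M_1^\perp$ exactly when $\langle x,y\rangle_C$ is holomorphic for all $x\in M_1$.

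**Lemma 4.5.** *On the annulus attached to $]0,r]$, the module $M_1$ generates $\mathcal V$, and $\langle\ ,\ \rangle_C$ is perfect.*

*Proof.* By Nakayama we may take $A$ to be a field and replace $M_1$ by its image. Then $M_1\subset M_1^\perp\subset\mathbf V^{]0,r]}$, by Proposition 4.4.

The space $\mathbf V^{]0,r]}$ contains no nonzero module over the Robba ring of $C$: one can divide a section by a polynomial so as to create a pole. So $M_1$ has full generic rank, since otherwise its annihilator for $\langle\ ,\ \rangle_C$ would be such a module.

Choose a generic basis in $M_1$. Its Gram matrix is holomorphic on $\mathbb D$ and generically invertible. Using this matrix, we regard the elements of $M_1^\perp$ as meromorphic vector-valued functions on $\mathbb D$, with poles bounded by its determinant. Then $M_1$ generates a vector bundle $\mathcal E_1$ on $\mathbb D$. Let $\mathcal E$ be its dual for the form. On the annulus we have $\mathcal E_1\subset\mathcal V\subset\mathcal E$.

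Suppose that $\mathcal V\neq\mathcal E$ at some point of the annulus. Theorem B gives a global section of $\mathcal E$ which lies in $\mathcal V$ at all the other points of the annulus, but not at this one. It is an element of $M_1^\perp$ outside $\mathbf V^{]0,r]}$, a contradiction. So $\mathcal E=\mathcal V$ on the annulus. Dualising gives $\mathcal E_1=\mathcal V^\vee\supset\mathcal V$, which proves both assertions. ∎

*Proof of Theorem 1.2, parts 1) to 3).* Let $\mathbb D_n$ be the closed disc bounded by the circle attached to $s_n$. Choose $x_1,\dots,x_d\in M_1$ generating $\mathcal V$ over $[s_n,r]$. The map $y\mapsto(\langle y,x_i\rangle_C)_i$ embeds the $\mathcal O(\operatorname{Sp}A\times\mathbb D_n)$-span of $M_1$ into a free module of rank $d$. So this span is finitely generated.

By flatness of restriction, these spans form a coherent sheaf $\mathcal E_1$ on $\operatorname{Sp}A\times\mathbb D$ which extends $\mathcal V$. Let $\mathcal E=\mathcal E_1^\vee$. It also extends $\mathcal V$, through the form, and its global sections are $M_1^\perp=M$.

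The fibres of $\mathcal E$ have bounded dimension, so it is generated by finitely many global sections [Be, §2.2]. For any $A\to A'$, the sheaf attached to $\Delta_{A'}$ is the dual of the pullback of $\mathcal E_1$. Duals commute with flat pullback, and 1) follows.

Next, $M^\perp$ is the module of sections of $\mathcal E^\vee\subset\mathcal E$. The quotient sheaf is supported in $\mathbb D_0$, so $M/M^\perp$ is finite over $A$.

Let $e$ be the rank of $\mathcal V$, and consider the $e\times e$ Gram determinants of elements of $M_1$. Over a field, $M=M^\perp$ exactly when these determinants have no common zero on $\mathbb D$. Their common zero locus lies in $\operatorname{Sp}A\times\mathbb D_0$ by Lemma 4.5. Its image is the set of special points, which is therefore Zariski closed.

All Gram determinants of size $e+1$ vanish, since they do so on the annulus. The form on $\mathcal E_1$ has no kernel. So, near a point where a determinant of size $e$ is invertible, $\mathcal E_1$ is free of rank $e$ and the form is perfect. Thus $\mathcal E_1=\mathcal E=\mathcal E^\vee$ is locally free above the non-special points. In particular, the values of $\{\ ,\ \}$ on $M\times M$ are supported on the special set. This gives 2).

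If no point is special, then $\mathcal E$ is a self-dual vector bundle which commutes with every base change. So $M$ is finite projective over $\mathcal R_A^+$, and
$$\mathbf V=\mathcal R_A\otimes_{\mathcal R_A^+}M,\qquad\Pi(\Delta)=(\mathcal R_A/\mathcal R_A^+)\otimes_{\mathcal R_A^+}M.$$
The residue pairing identifies $\mathcal R_A/\mathcal R_A^+$ with the locally analytic functions from $C$ to $A$, whose dual is $\mathcal R_A^+$. This gives the exact sequence of 3).

Finally, pairing with $M$ defines continuous $K$-equivariant maps $\mathbf V^{[s_n,s_n]}\to\Pi(\Delta)$, whose images exhaust $\Pi(\Delta)$. Hence $\Pi(\Delta)$ is locally analytic. ∎

### 4.4. The special points

*Proof of Theorem 1.2, parts 4) and 5).* Let $A$ be a field, which we enlarge as needed. If $M/M^\perp\neq0$, this finite-dimensional representation has an irreducible quotient $\mathrm{Sym}^j\otimes(\epsilon\circ\det)$.

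The relations (2) are Casimir relations, so they hold on all of $\mathbf V$. Applied to the two extreme weight vectors, they show that the roots of $P$ differ by $j+1$.

The operator $\pi$ has the eigenvalue $\epsilon(p)$ on this quotient. By Proposition 4.4, $\epsilon(p)^{-1}$ is irregular. As $\omega(p)=p^j\epsilon(p)^2$, the space $\mathrm{Sol}$ contains an eigenvector of $\varphi$ and $\Gamma$ with $\varphi$-eigenvalue in $\epsilon(p)p^{\mathbf Z}$. It gives a triangulation with $\delta_1(p)\in\epsilon(p)p^{\mathbf Z}$ [Co3, lemme 3.2]. Since $\delta_1(p)\delta_2(p)=\omega(p)$, this proves 4).

Now let $\Delta=D_{\rm rig}(V)$ with $V$ absolutely irreducible. Our sheaf is of analytic type, so it coincides with Colmez's, by the uniqueness recalled in §1.2. Let $M'=(\Pi(V)^{\rm an})^*\otimes\omega\subset\mathbf V$.

As $\Pi(V)$ is unitary, $\pi$ has no eigenvalue of absolute value different from $1$ on $\mathbf V/M'$. Hence $E_\alpha\subset M'$ for $|\alpha|\neq1$. Lemma 4.2 gives $M'=M'^\perp\subset M$, and so $M^\perp\subset M'$.

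Thus $M/M'$ is a finite-dimensional subrepresentation of $\Pi(V)$. It is zero, because $\Pi(V)$ is irreducible and infinite-dimensional. So $M=M'=M^\perp$. ∎

### 4.5. Jacquet modules and faithfulness

*Proof of Theorem 1.3.* 1) Suppose that $u^+y=0$. Then $\operatorname{Res}_{\mathbf Z_p}y=0$, since $t$ is injective on $\Delta$. So $y=wz$ with $z\in\Delta$ and $u^-z=0$, that is, $P(\nabla)z=0$.

For the converse we may assume that $A$ is Artinian. The kernel $\mathrm{Sol}$ of $P(\nabla)$ is then finite-dimensional, by dévissage from the case of a field. The space $w\,\mathrm{Sol}$ is stable under $\pi$, so it lies in $M$. It is killed by $u^+$, so it is fixed by an open subgroup of $U$. Conjugating by powers of $\pi$, as in [Do2], shows that it is fixed by $U$.

2) Let $f:M(\Delta)\to M(\Delta')$ be an isomorphism. Both are faithful $A$-modules, so the central characters agree, and (2) shows that the Sen polynomials agree.

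The map $f$ is $\mathcal D(C,A)$-linear. By Theorem 1.2 it extends to isomorphisms $\mathbf V^I\to\mathbf V'^I$, linear over the functions on the annulus. After a quadratic extension, $\mathfrak g$ has a basis of eigenvectors for $C$. Each acts semilinearly with respect to a translation of $\mathbb D$. So the extension of $f$ commutes with $\mathfrak g$.

On a circle, the generator $Y=p^{-3}\log(1+Z)$ of $\operatorname{Lie}C$ is invertible. Since $Z^{-1}\in Y^{-1}\mathcal R_A^+$, the union $\bigcup_jY^{-j}M$ is dense in the sections over that circle. For $k\in K$, the maps $f$ and $k^{-1}fk$ commute with $\mathfrak g$ and agree on $M$. Hence they are equal.

Now let $Z$ be the element attached to $\Gamma$. For large $n$,
$$\mathbf V^{[s_n,s_n]}=\mathcal G^{[s_n,s_n]}\oplus\Big(\varphi\Delta^{[s_{n-1},s_{n-1}]}\oplus w\varphi\Delta^{[s_{n-1},s_{n-1}]}\Big).$$
On the first summand, $\|Z^j\|=O(\rho_n^j)$ for $j\in\mathbf Z$. On the second, the spectral radius of $Z$ is less than $\rho_n$, by Lemma 2.2 and the relation $w\sigma_aw=\omega(a)\sigma_a^{-1}$. A continuous map commuting with $Z$ preserves these two summands.

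So $f$ commutes with $\operatorname{Res}_{\mathbf Z_p^*}$ and with its $K$-conjugates. It therefore commutes with restriction to each residue disc, and induces an $\mathcal R_A$-linear $\Gamma$-isomorphism $h:\Delta\to\Delta'$.

For $v\in M$ we have $\varphi(\operatorname{Res}_{\mathbf Z_p}v)=\operatorname{Res}_{p\mathbf Z_p}(\pi v)$. So $h\varphi-\varphi h$ vanishes on $\operatorname{Res}_{\mathbf Z_p}M$. Its components $\psi\circ(1+T)^{-i}\circ(h\varphi-\varphi h)$ are $\mathcal R_A$-linear.

A nonzero linear form on $\Delta$ vanishing on $\operatorname{Res}_{\mathbf Z_p}M$ would give a nonzero $\mathcal R_A$-submodule of $\Delta$ contained in $M^\perp\subset\mathbf V^{]0,r]}$. This is impossible, since such a submodule contains sections with poles on the annulus. Thus $h$ commutes with $\varphi$, and it induces $f$. It is unique because $M$ generates $\mathcal V$. ∎

**Remark 4.6.** Let $\Delta$ be non-special over a field $k$, and take $A=k[\varepsilon]/(\varepsilon^2)$. Theorems 1.2 and 1.3 give an injection from the first-order deformations of $\Delta$ to those of $\Pi(\Delta)$. We do not prove that it is surjective. At special points we make no claim about non-flat base change.
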